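\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\err}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Faber--Krahn domains in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We study the open subsets of the Heisenberg group $\Hn$ which minimize the first Dirichlet eigenvalue of the sub-Laplacian under a volume constraint. We prove that for $n\ge6$ every optimal domain is, up to a left translation, a solid of revolution symmetric about the plane $\{t=0\}$. No regularity or symmetry is assumed. As a corollary, in these dimensions the sharp Faber--Krahn constant of $\Hn$ equals that of the Grushin Laplacian. For every $n\ge1$ we also prove that optimal domains exist and are never convex. In particular, the Pansu ball is not optimal.

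\section{Introduction}

This paper concerns the sub-Laplacian of the Heisenberg group $\Hn=\mathbb{C}^n\times\R$,
\[
\Delta_H:=\Delta_z+\frac{|z|^2}{4}\partial_t^2+\partial_\theta\partial_t ,
\]
where $\partial_\theta$ generates the rotations $z\mapsto e^{i\theta}z$. Dropping the last term gives the Grushin Laplacian $\Delta_G:=\Delta_z+\frac{|z|^2}{4}\partial_t^2$. Let $\lambda_1[\Omega]$ be the first Dirichlet eigenvalue of $-\Delta_H$ on an open set $\Omega$ of finite measure, and let $Q:=2n+2$. We are interested in the sets attaining
\begin{equation}\label{FK}
C_n:=\inf_\Omega\ \lambda_1[\Omega]\,|\Omega|^{2/Q}.
\end{equation}

For the Laplacian, Faber \cite{Fa} and Krahn \cite{Kr} proved by rearrangement that the optimal set is a ball. Bucur and Freitas \cite{BF} give a proof by reflections (see also Mari\c s \cite{Ma}). For degenerate operators much less is known. Lamberti, Luzzini and Musolino \cite{LLM} computed the shape differential of the Grushin eigenvalues, derived the overdetermined problem satisfied by critical shapes, and left the optimal shapes as an open problem. Luzzini, Provenzano and Stubbe \cite{LPS} solved the Grushin problem in the class of cartesian products. In $\Hn$, Frank and Helffer \cite{FH} obtained lower bounds for $C_n$ in connection with Pleijel's theorem, and Frank, Laptev and Suragan \cite{FLS} record that the analog of the Faber--Krahn theorem is not known.

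The obstacle to symmetry is the term $\partial_\theta\partial_t$. Because of it, $\Delta_H$ commutes with no reflection in a hyperplane. The moving plane method of Birindelli and Prajapat \cite{BP}, for instance, applies to functions already known to be cylindrically symmetric. The sharp inequalities of Jerison and Lee \cite{JL} and of Frank and Lieb \cite{FL} rely on conformal invariance and on explicit extremals. An explicit model is also used by Chen, Kao and Lien \cite{CKL1,CKL2,CKL3} in their recent work on Pansu's isoperimetric conjecture \cite{Pa}. Problem \eqref{FK} is not conformally invariant, and no candidate for its solution is available.

Our main result is Theorem \ref{main}, which states that for $n\ge6$ the first eigenfunction of \emph{every} optimal domain depends only on $|z|$ and $t$, after a left translation. In Theorem \ref{shape} we deduce that every optimal domain has the form
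\[
\Omega=\{(z,t):\ |z|<R,\ |t|<\ell(|z|)\},
\]
so that \eqref{FK} reduces to a problem in two variables. In Corollary \ref{grushin} we show that $C_n$ is then also the Faber--Krahn constant of $\Delta_G$. For all $n\ge1$, we prove that optimal domains exist (Theorem \ref{exist}) and are not convex (Theorem \ref{nonconvex}). Hence neither the Pansu ball nor the Kor\'anyi ball solves \eqref{FK}. We do not prove symmetry for $n\le5$, and we do not determine the profile $\ell$ or prove its uniqueness.

The proof of symmetry uses only the first and second variations. We split the gradient of the eigenfunction along the spheres $\{|z|=r\}$ into its component $\tau$ along the Hopf circles and the remainder $\xi$. After placing the barycenter on the $t$-axis, one family of test functions and a conservation law give
\[
\int|\xi|^2\le\frac{4(n-1)}{n(n-2)}\int\tau^2 .
\]
A second family, nonlinear in the gradient, gives
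\[
(8n-31)\int\tau^2\le19\int|\xi|^2 .
\]
For $n\ge6$ these inequalities force $\xi=0$ and $\tau=0$. Since nothing is known about the boundary, we derive them for a smooth approximating problem.

Several ingredients are classical. Averaging the second variation over conformal vector fields of the sphere goes back to Lawson and Simons \cite{LS} and Xin \cite{Xi}. Balancing test functions by the choice of a center is the device of Hersch \cite{He}, also used in \cite{FL}. Testing with the length of a gradient is due to Sternberg and Zumbrun \cite{SZ}; see Ferrari and Valdinoci \cite{FV} for the Heisenberg group. The penalization which selects a given minimizer is in the spirit of Cicalese and Leonardi \cite{CL}. The arguments of Section \ref{sec:min} adapt those of Lions \cite{Li} and of Alt and Caffarelli \cite{AC}. Finer regularity for the Bernoulli problem in Carnot groups is proved by Ferrari, Forcillo and Merlino \cite{FFM}.

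Section \ref{sec:not} fixes the notation and recalls known facts. Section \ref{sec:min} deals with existence and basic properties of minimizers. The two inequalities above are proved in Section \ref{sec:second} and applied in Section \ref{sec:sym}. In Section \ref{sec:shape} we describe the optimal shapes, and in Section \ref{sec:gru} we return to the Grushin Laplacian.

\section{Notation and preliminaries}\label{sec:not}

We denote by $\langle\cdot,\cdot\rangle$ the Euclidean scalar product of $\mathbb{C}^n=\R^{2n}$. The group law and the horizontal gradient are
\[
(z,t)\cdot(z',t')=\big(z+z',\,t+t'+\tfrac12\langle iz,z'\rangle\big),\qquad
\nabla_Hu=\nabla_zu+\tfrac12\,iz\,u_t .
\]
The gauge $N(z,t):=(|z|^4+16t^2)^{1/4}$ satisfies $|\nabla_HN|\le1$. We set $B_\rho:=\{N<\rho\}$ and $B_\rho(p):=p\cdot B_\rho$. Integrals without a domain are taken over $\Hn$ with respect to Lebesgue measure. We write
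\[
\E(u):=\int|\nabla_Hu|^2,\qquad \M(u):=\int u^2,\qquad \V(u):=|\{u\ne0\}| .
\]
These functionals are invariant under left translations, under $U(n)$ acting on $z$, and under $(z,t)\mapsto(\bar z,-t)$. We let $S^1_0(\Omega)$ be the completion of $C_c^\infty(\Omega)$ for the norm $(\E+\M)^{1/2}$, and $S^1:=S^1_0(\Hn)$. Thus $\lambda_1[\Omega]$ is the infimum of $\E/\M$ over $S^1_0(\Omega)\setminus\{0\}$.

The following facts are standard; see Folland \cite{Fo}, Jerison \cite{Je}, Capogna, Danielli and Garofalo \cite{CDG}, and Bony \cite{Bo}.

\begin{theorem}\label{known}
\begin{itemize}
\item[(i)] There is $C_0$ such that $\|u\|_{2Q/(Q-2)}^2\le C_0\E(u)$ for $u\in S^1$. The embedding of $S^1$ in $L^2_{\rm loc}$ is compact.
\item[(ii)] If $u\in S^1$ and $\int_{B_\rho(p)}|\nabla_Hu|^2\le C\rho^{Q-1}$ for all $p$ and all small $\rho$, then $u$ is H\"older continuous.
\item[(iii)] If $u\ge0$ and $-\Delta_Hu\le cu+c'$ weakly in $B_2(p)$, with $c,c'\ge0$, then $\sup_{B_1(p)}u\le C(c,n)(\|u\|_{L^2(B_2(p))}+c')$.
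\item[(iv)] $\Delta_H$ satisfies interior $L^q$ and Schauder estimates of all orders for left-invariant derivatives. If $\Delta_Hh=0$ in $B_\rho(p)$, then $\int_{B_{\kappa\rho}(p)}|\nabla_Hh|^2\le C\kappa^Q\int_{B_\rho(p)}|\nabla_Hh|^2$ for $0<\kappa<1$.
\item[(v)] A smooth function $v\ge0$ with $\Delta_Hv\le0$ in a connected open set is either positive or identically zero.
\end{itemize}
\end{theorem}

By (i) and H\"older's inequality, for every measurable set $G$,
\begin{equation}\label{sob}
\int_Gu^2\le C_0|G|^{2/Q}\E(u)\qquad\forall u\in S^1 .
\end{equation}
In particular, if $|\Omega|<\infty$, then $S^1_0(\Omega)$ is compactly embedded in $L^2$ and $\lambda_1[\Omega]$ is attained.

We use polar coordinates $z=r\omega$, with $\omega$ in the unit sphere $S$ of $\R^{2n}$. The symbols $\nabla_S$, $\nabla_S^2$, $\Delta_S$ denote the gradient, Hessian and Laplacian of the round metric of $S$, taken at fixed $(r,t)$. Thus $\partial_\theta v=\langle\nabla_Sv,i\omega\rangle$. We let $\nabla_bv$ be the projection of $\nabla_Sv$ on $\mathcal H:=\{\omega,i\omega\}^\perp$, a subspace invariant under multiplication by $i$. With $Y:=\frac1r\partial_\theta+\frac r2\partial_t$, we have
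\begin{equation}\label{polar}
\begin{split}
|\nabla_Hv|^2&=v_r^2+(Yv)^2+r^{-2}|\nabla_bv|^2,\\
\Delta_H&=\partial_r^2+\frac{2n-1}{r}\partial_r+Y^2+r^{-2}(\Delta_S-\partial_\theta^2).
\end{split}
\end{equation}
A function is \emph{cylindrically symmetric} if it depends only on $(r,t)$.

\section{The minimization problem}\label{sec:min}

In this section $n\ge1$. Let $C_n'$ be the infimum of $\E\V^{2/Q}/\M$ over $S^1\setminus\{0\}$. Then $0<C_n'\le C_n$ by \eqref{sob}, and we shall see that $C_n'=C_n$. We set
\[
\vartheta:=\frac{Q}{Q+2},\qquad a:=\vartheta^{-\vartheta}(1-\vartheta)^{\vartheta-1}(C_n')^\vartheta,\qquad
\J:=\E+\V-a\M^\vartheta .
\]
The arithmetic--geometric mean inequality gives
\[
\E+\V\ge\vartheta^{-\vartheta}(1-\vartheta)^{\vartheta-1}(\E\V^{2/Q})^\vartheta,
\]
and equality can be achieved by multiplying $u$ by a constant. Hence $\J\ge0$, and $u\neq 0$ attains $C_n'$ if and only if $\J$ vanishes at a positive multiple of $u$. Replacing $u$ by $\rho^{-1}u(\rho z,\rho^2t)$ multiplies $\J$ by $\rho^{-Q}$ and $\M$ by $\rho^{-Q-2}$, so we may normalize $\M$.

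\begin{definition}
A \emph{minimizer} is a function $u\in S^1\setminus\{0\}$ with $u\ge0$ and $\J(u)=0$. We associate with it the number $\lambda:=a\vartheta\M(u)^{\vartheta-1}$ and the set $\Omega:=\{u>0\}$, which we call an \emph{optimal domain}.
\end{definition}

For $R\ge1$ we fix cut-off functions $\chi_1,\chi_2$ with values in $[0,1]$ such that $\chi_1=1$ in $B_R$, $\chi_2=1$ outside $B_{3R}$, $\chi_1\chi_2=0$, and $|\nabla_H\chi_l|\le C/R$. If $v_j\rightharpoonup v$ in $S^1$ and $\M(v_j)\to\M(v)+\mu$, then local compactness gives
\begin{equation}\label{split}
\begin{gathered}
\E(\chi_1v_j)+\E(\chi_2v_j)\le\E(v_j)+C/R,\\
\M(\chi_1v_j)\to\M(\chi_1v),\qquad \liminf_j\M(\chi_2v_j)\ge\mu ,
\end{gathered}
\end{equation}
with $C$ independent of $j$ and $R$.

\begin{lemma}\label{compact}
Let $v_j\rightharpoonup v\ne0$ in $S^1$ and $\J(v_j)\to0$. Then $v_j\to v$ in $L^2$, $\J(v)=0$, and $\V(v_j)\to\V(v)$.
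\end{lemma}

\begin{proof}
We may assume that $v_j\to v$ a.e.\ and $\M(v_j)\to\M(v)+\mu$. We add the inequalities $\J(\chi_1v_j)\ge0$ and $\J(\chi_2v_j)\ge0$, and use \eqref{split} together with $\V(\chi_1v_j)+\V(\chi_2v_j)\le\V(v_j)$. Letting $j\to\infty$ and then $R\to\infty$, we get $\M(v)^\vartheta+\mu^\vartheta\le(\M(v)+\mu)^\vartheta$. Hence $\mu=0$. The other claims follow from $\J(v)\ge0$ and the lower semicontinuity of $\E$ and $\V$.
\end{proof}

\begin{theorem}\label{exist}
Minimizers exist, and every minimizer $u$ has the following properties.
\begin{itemize}
\item[(i)] For every bounded function $\zeta$ with bounded horizontal gradient,
\begin{equation}\label{gs}
\E(\zeta u)=\lambda\M(\zeta u)+\int|\nabla_H\zeta|^2u^2 .
\end{equation}
\item[(ii)] There is $c_0>0$ such that, if $\rho\le1$ and $\int_{B_\rho(p)}u^2\le c_0\rho^{Q+2}$, then $u=0$ in $B_{\rho/2}(p)$.
\item[(iii)] $u$ is continuous, $\Omega$ is bounded, open and connected, and $u$ is a smooth solution of $-\Delta_Hu=\lambda u$ in $\Omega$.
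\item[(iv)] $\lambda=\lambda_1[\Omega]$ and $\lambda|\Omega|^{2/Q}=C_n'=C_n$.
\end{itemize}
Conversely, every open set attaining \eqref{FK} coincides with an optimal domain up to a null set.
\end{theorem}

\begin{proof}
Take $v_j\ge0$ with $\M(v_j)=1$ and $\J(v_j)\to0$. H\"older's inequality, and the Sobolev inequality on a covering by unit balls with bounded overlap, give
\[
\V(v_j)^{-2/Q}\le\int v_j^{2+4/Q}\le C\big(\E(v_j)+1\big)\sup_p\Big(\int_{B_1(p)}v_j^2\Big)^{2/Q}.
\]
So, after left translations, a subsequence has a nonzero weak limit. This limit is a minimizer by Lemma \ref{compact}.

For (i), we differentiate $\J((1+s\zeta^2)u)$ at $s=0$, noting that $\V$ is constant for small $|s|$.

For (ii), let $\chi$ be a cut-off function with values in $[0,1]$. By \eqref{gs} we have $\E((1-\chi)u)\le\E(u)+\int|\nabla_H\chi|^2u^2$. Thus $\J((1-\chi)u)\ge\J(u)$ yields
\[
|\Omega\cap\{\chi=1\}|\le\int|\nabla_H\chi|^2u^2+C\int_{\{\chi>0\}}u^2 .
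\]
Let $\rho/2\le\rho'<\rho''\le\rho$, and let $B$ be the ball centered at $p$ with radius $(\rho'+\rho'')/2$. We use the last inequality to bound $|\Omega\cap B|$. We then apply \eqref{sob} and \eqref{gs} to $\zeta u$, where $\zeta$ is supported in $\overline B$ and equals $1$ in $B_{\rho'}(p)$. For $y(s):=\rho^{-Q-2}\int_{B_s(p)}u^2$ we obtain
\[
y(\rho')\le C\Big(\frac{\rho}{\rho''-\rho'}\Big)^{2+4/Q}y(\rho'')^{1+2/Q}.
\]
Iterating along the radii $(1+2^{-k})\rho/2$ shows that $y(\rho/2)=0$ if $y(\rho)$ is small. This proves (ii). Since $u\in L^2$, it also proves that $u$ has compact support.

We turn to (iii). Let $0\le\varphi\in C_c^\infty$ and $s>0$. The function $(u-s\varphi)_+$ satisfies $\E\le\E(u-s\varphi)$, $\V\le\V(u)$ and $\M\ge\M(u)-2s\int u\varphi$. Letting $s\to0$ in $\J((u-s\varphi)_+)\ge\J(u)$, we get $-\Delta_Hu\le\lambda u$ weakly. Hence $u$ is bounded.

Let $h$ be the $\Delta_H$-harmonic replacement of $u$ in a small ball $B_\rho(p)$. Then $0\le h\le\|u\|_\infty$, and $\J(h)\ge\J(u)$ gives $\int|\nabla_H(u-h)|^2\le C\rho^Q$. By Theorem \ref{known}(iv), the function $\Phi(\rho):=\int_{B_\rho(p)}|\nabla_Hu|^2$ satisfies $\Phi(\kappa\rho)\le C\kappa^Q\Phi(\rho)+C\rho^Q$. Iteration gives $\Phi(\rho)\le C\rho^{Q-1}$, so $u$ is continuous and $\Omega$ is open.

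Variations supported in $\Omega$ do not increase $\V$. This gives the equation, and hence smoothness in $\Omega$. The functions $(u-s)_+$, $s>0$, are Lipschitz, have compact support in $\Omega$, and converge to $u$ in $S^1$. If $\Omega$ were disconnected, $u$ would therefore be the sum of two nonzero functions of $S^1$ with disjoint positivity sets. This contradicts $\J\ge0$, because $s\mapsto s^\vartheta$ is strictly subadditive.

The same approximation shows that $u\in S^1_0(\Omega)$. By \eqref{gs} with $\zeta=1$, we get $C_n\le\lambda_1[\Omega]|\Omega|^{2/Q}\le\lambda|\Omega|^{2/Q}=C_n'$, which proves (iv). Finally, suppose that an open set attains \eqref{FK}. The absolute value of a first eigenfunction attains $C_n'$, so it is a multiple of a minimizer, and it is positive a.e.\ in that set.
\end{proof}

We shall need a bound on the horizontal spread of a minimizer. It follows from a half-space version of the Krahn--Szeg\H o argument.

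\begin{lemma}\label{variance}
Let $u$ be a minimizer and $c:=\M(u)^{-1}\int zu^2$. For every unit vector $e\in\R^{2n}$,
\[
\frac{4\lambda}{(Q+2)\M(u)}\int\langle z-c,e\rangle^2u^2\le\frac{2}{\log2}<3 .
\]
\end{lemma}

\begin{proof}
Choose $s$ so that the hyperplane $\{\langle z,e\rangle=s\}$ divides $\Omega$ into two parts of equal measure, and let $w_\pm:=(\langle z,e\rangle-s)_\pm u$. By Theorem \ref{exist}(iv), $\E(w_\pm)\ge2^{2/Q}\lambda\M(w_\pm)$. Adding these inequalities and using \eqref{gs}, we get
\[
(2^{2/Q}-1)\,\lambda\int(\langle z,e\rangle-s)^2u^2\le\M(u).
\]
The integral does not increase if $s$ is replaced by $\langle c,e\rangle$. Moreover $2^{2/Q}-1\ge(2\log2)/Q$.
\end{proof}

\section{Second variation estimates}\label{sec:second}

In this section $n\ge2$ and $m:=n-1$. The sphere $S$ has dimension $2m+1$ and Ricci curvature $2m$. For a smooth function $u$ we set
\[
\tau:=\partial_\theta u,\qquad \xi:=\nabla_bu,\qquad \phi:=|\nabla_Su|=(|\xi|^2+\tau^2)^{1/2}.
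\]
The tangent field $i\xi$ equals $i\nabla_Su+\tau\omega$. The derivative of $\nabla_Su$ in a tangent direction $X$ is $\nabla_S^2u(X)-(Xu)\omega$. Since the Hessian is symmetric and $i$ is skew, the tangential divergence of $i\nabla_Su$ is $-\tau$. That of $\tau\omega$ is $(2m+1)\tau$. Hence
\begin{equation}\label{levi}
\int_S\langle i\xi,\nabla_Sv\rangle=-2m\int_S\tau v\qquad\forall v\in C^\infty(S).
\end{equation}

\begin{lemma}\label{sphere}
Let $u\in C^\infty(S)$ and $K:=|\nabla_S^2u|^2+2m\phi^2-|\nabla_S\tau|^2-|\nabla_b\phi|^2$. Then
\[
\int_SK\ge(2m-14)\int_S|\xi|^2+(10m-18)\int_S\tau^2 .
\]
\end{lemma}

\begin{proof}
Let $A$ be the restriction of $\nabla_S^2u$ to $\mathcal H$, and define $b\in\mathcal H$ by $\langle b,X\rangle=\nabla_S^2u(X,i\omega)$ for $X\in\mathcal H$. Differentiating $\tau=\langle\nabla_Su,i\omega\rangle$ and $\phi^2$, we get
\[
\nabla_b\tau=b-i\xi,\qquad \partial_\theta\tau=\nabla_S^2u(i\omega,i\omega),\qquad \phi\nabla_b\phi=A\xi+\tau b .
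\]
Therefore
\begin{equation}\label{K}
K=K_0+2\langle b,i\xi\rangle+(2m-1)|\xi|^2+2m\tau^2,\qquad K_0:=|A|^2+|b|^2-|\nabla_b\phi|^2 .
\end{equation}
We claim that, almost everywhere,
\begin{equation}\label{K0}
K_0\ge-6\langle b,i\xi\rangle-9|\xi|^2-18\tau^2 .
\end{equation}
This is clear on $\{\xi=0\}$, where $K_0\ge0$ almost everywhere. At any other point, take an orthonormal basis of $\mathcal H$ with $e_1=\xi/|\xi|$ and $e_2=ie_1$. Then $e_j\phi=(|\xi|A_{1j}+\tau b_j)/\phi$, and so
\[
A_{1j}^2+b_j^2-(e_j\phi)^2=w_j^2,\qquad w_j:=(|\xi|b_j-\tau A_{1j})/\phi .
\]
Since $|A|^2\ge\sum_jA_{1j}^2+A_{21}^2$ and $A$ is symmetric, we have $K_0\ge A_{12}^2+w_2^2$. Moreover $\langle b,i\xi\rangle=\tau A_{12}+\phi w_2$. Thus \eqref{K0} follows from $(A_{12}+3\tau)^2+(w_2+3\phi)^2\ge0$.

By \eqref{levi}, $\int_S\langle b,i\xi\rangle=\int_S(|\xi|^2-2m\tau^2)$. Inserting \eqref{K0} in \eqref{K} and integrating, we obtain the statement.
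\end{proof}

For the rest of this section, $f\in C^\infty(\R)$ satisfies $f(0)=0$, $g\in C_c^\infty(B_{R_0})$, and $u$ is a real Schwartz function such that
\begin{equation}\label{eq}
\Delta_Hu+f(u)=g .
\end{equation}
We set $\B(\varphi):=\int(|\nabla_H\varphi|^2-f'(u)\varphi^2)$, and we sum $\B$ over the components when $\varphi$ is vector valued. The symbol $\err$ denotes any quantity bounded in absolute value by $C(n,R_0)\|u\|_2\|g\|_{C^2}$. In each occurrence below, this bound is obtained by moving a derivative from $u$ to $g$.

\begin{lemma}\label{first}
Let $\sigma:=\frac{m-1}{m+1}$ and $Wv:=r\big(\nabla_Sv+\sigma(\partial_\theta v)\,i\omega\big)\in\R^{2n}$. Then
\[
\int u\,Wu=\frac{2m+1+\sigma}{2}\int zu^2,\qquad
\B(Wu)=-(2m-2)\int|\xi|^2+\frac{8m}{m+1}\int\tau^2+\err .
\]
\end{lemma}

\begin{proof}
The first formula follows from $u\,Wu=\frac12W(u^2)$ and the identities $\int_S\nabla_Sv=(2m+1)\int_Sv\omega$ and $\int_S(\partial_\theta v)\,i\omega=\int_Sv\omega$.

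Next we derive a conservation law by testing \eqref{eq} with $t\tau$. The terms $t\langle\nabla_Hu,\nabla_H\tau\rangle$ and $tf(u)\tau$ are $\theta$-derivatives, so they integrate to zero. Since $\langle\nabla_Hu,\nabla_Ht\rangle=\frac12\tau+\frac{r^2}{4}u_t$, we obtain
\begin{equation}\label{cons}
\int r^2\tau u_t=-2\int\tau^2+\err .
\end{equation}

We have $Wv=|z|^2\nabla_zv-\langle z,\nabla_zv\rangle z+\sigma(\partial_\theta v)\,iz$, so the components of $W$ are vector fields with polynomial coefficients. Applying $W$ to \eqref{eq} gives
\begin{equation}\label{comm}
\B(Wu)=-\int\langle Wu,[\Delta_H,W]u\rangle+\err .
\end{equation}
Let $W_0:=r^{-1}W$ and $F:=W_0u=\xi+(1+\sigma)\tau\,i\omega$. Equivariance under $z\mapsto e^{i\theta}z$ gives $[\partial_\theta,W_0]=iW_0$. Hence
\[
[\Delta_H,W]u=\Big(2F_r+\frac{2n-1}{r}F\Big)+\frac1r[\Delta_S,W_0]u+r\,iF_t .
\]
We pair the three terms with $Wu=rF$. An integration by parts in $r$ shows that the first contributes $-\int|F|^2$.

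For the second term, we use the polarized Bochner formula and $\nabla_S^2\omega_j=-\omega_j\,\mathrm{Id}$ to get
\[
[\Delta_S,\nabla_S]u=(2m-1)\nabla_Su-2\omega\Delta_Su .
\]
Moreover $\Delta_S(\tau\,i\omega)-(\Delta_S\tau)\,i\omega=2i\nabla_S\tau-(2m+1)\tau\,i\omega$. We have $F\perp\omega$ and $\langle F,i\nabla_S\tau\rangle=-\langle i\xi,\nabla_S\tau\rangle$. By \eqref{levi}, the second term therefore contributes
\[
(2m-1)\int|\xi|^2+\Big[(2m-1)(1+\sigma)+4m\sigma-(2m+1)\sigma(1+\sigma)\Big]\int\tau^2 .
\]

Finally, $\langle F,iF_t\rangle=-\langle i\xi,\nabla_Su_t\rangle$. By \eqref{levi} and \eqref{cons}, the third term contributes
\[
2m\int r^2\tau u_t=-4m\int\tau^2+\err .
\]
Substituting the three contributions in \eqref{comm}, we find
\[
\B(Wu)=-(2m-2)\int|\xi|^2+\Big[(2m+2)(1+\sigma^2)-(4m-4)\sigma\Big]\int\tau^2+\err .
\]
For our value of $\sigma$, the last bracket equals $8m/(m+1)$.
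\end{proof}

\begin{lemma}\label{second}
The components of $z\phi$ belong to $S^1$, and
\[
\B(z\phi)\le16\int|\xi|^2-(8m-20)\int\tau^2+\err .
\]
\end{lemma}

\begin{proof}
In real coordinates, $\phi$ is the length of the vector $(z_j\partial_ku-z_k\partial_ju)_{j<k}$. So $\phi$ is Lipschitz and decays rapidly together with its gradient, and $\phi^2$ is a Schwartz function. An integration by parts gives
\begin{equation}\label{zphi}
\B(z\phi)=2n\int\phi^2-\int r^2\Big(\tfrac12\Delta_H\phi^2+f'(u)\phi^2-|\nabla_H\phi|^2\Big).
\end{equation}
Let $\Gamma(v,w):=\langle\nabla_Sv,\nabla_Sw\rangle$. Each $D\in\{\partial_r,Y,\partial_\theta\}$ satisfies $D\Gamma(v,w)=\Gamma(Dv,w)+\Gamma(v,Dw)$. Hence
\[
\tfrac12D^2\phi^2=\Gamma(u,D^2u)+|\nabla_SDu|^2,\qquad |D\phi|\le|\nabla_SDu|\quad\text{a.e.}
\]
Together with \eqref{polar} and the Bochner formula on $S$, this yields
\[
\tfrac12\Delta_H\phi^2-\Gamma(u,\Delta_Hu)-|\nabla_H\phi|^2\ge r^{-2}K\quad\text{a.e.},
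\]
with $K$ as in Lemma \ref{sphere}. By \eqref{eq}, $\Gamma(u,\Delta_Hu)=-f'(u)\phi^2+\Gamma(u,g)$. Thus \eqref{zphi} gives $\B(z\phi)\le(2m+2)\int\phi^2-\int K+\err$. We conclude by applying Lemma \ref{sphere} on each sphere.
\end{proof}

\begin{proposition}\label{rigid}
Let $n\ge6$ and $\gamma\ge0$. Suppose that
\begin{itemize}
\item[(a)] $\B(\varphi)+\gamma\big(\int u\varphi\big)^2\ge0$ for all $\varphi\in S^1$;
\item[(b)] $\int zu^2=0$, and $\gamma\int\langle z,e\rangle^2u^2\le3$ for all unit vectors $e$.
\end{itemize}
Then $\int|\nabla_Su|^2\le C(n,R_0)\|u\|_2\|g\|_{C^2}$.
\end{proposition}

\begin{proof}
By Lemma \ref{first} and (b), the components of $Wu$ are orthogonal to $u$. Hence $\B(Wu)\ge0$ by (a), that is,
\begin{equation}\label{I}
\int|\xi|^2\le\frac{4m}{m^2-1}\int\tau^2+\err .
\end{equation}
By (a), the Cauchy--Schwarz inequality and (b),
\[
\B(z\phi)\ge-\gamma\Big|\int zu\phi\Big|^2=-\gamma\max_{|e|=1}\Big(\int\langle z,e\rangle u\phi\Big)^2\ge-3\int\phi^2 .
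\]
Comparing with Lemma \ref{second}, we get
\begin{equation}\label{II}
(8m-23)\int\tau^2\le19\int|\xi|^2+\err .
\end{equation}
For $m\ge5$ we have
\[
19\cdot\frac{4m}{m^2-1}\le\frac{95}{6}<17\le8m-23 .
\]
So \eqref{I} and \eqref{II} bound $\int\tau^2$, and then $\int|\xi|^2$, as claimed.
\end{proof}

\section{Symmetry of the minimizers}\label{sec:sym}

A minimizer solves a free boundary problem, so Proposition \ref{rigid} does not apply to it directly. We approximate it by minimizers of smooth functionals.

\begin{theorem}\label{main}
Let $n\ge6$. Every minimizer is a left translate of a cylindrically symmetric function.
\end{theorem}

\begin{proof}
Let $u_0$ be a minimizer. We may assume that $\M(u_0)=1$. Fix $\eta\in(0,1/12)$ such that $2aC_0(16a\eta^2)^{2/Q}\le1$, and choose $0\le\psi\in C_c^\infty(\Hn)$ with $\|\psi-u_0\|_2\le\eta$. For $\eps,\delta\in(0,1)$ we set
\[
\V_\eps(v):=\int\frac{v^2}{\eps^2+v^2},\qquad
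\J_{\eps,\delta}(v):=\E(v)+\V_\eps(v)-a\M(v)^\vartheta+\delta\|v-\psi\|_2^2 .
\]
Note that $\J_{\eps,\delta}(|v|)\le\J_{\eps,\delta}(v)$ and $\J_{\eps,\delta}(u_0)\le\delta\eta^2$.

\medskip
\noindent\emph{Step 1: choice of $\eps$.} Let $\Sigma$ be the set of $v\ge0$ with $\J_{\eps,\delta}(v)\le2\delta\eta^2$. Since $\vartheta<1$, the sum $\E+\V_\eps+\M$ is bounded on $\Sigma$ by a constant independent of $\eps$. The function $\tilde v:=(v-\eps^{2/3})_+$ satisfies
\[
\E(\tilde v)\le\E(v),\qquad \V(\tilde v)\le(1+\eps^{2/3})\V_\eps(v),\qquad \|v-\tilde v\|_2^2\le2\eps^{4/3}\V_\eps(v).
\]
We can therefore choose $\eps=\eps(\delta)\le\delta$, with $4a\eps^2\le1$, so that
\[
0\le\J(\tilde v)\le\J_{\eps,\delta}(v)-\delta\|v-\psi\|_2^2+2\delta\eta^2\qquad\forall v\in\Sigma .
\]
It follows that
\begin{equation}\label{near}
\J(\tilde v)\le4\delta\eta^2,\qquad\|v-\psi\|_2\le2\eta,\qquad\|v-u_0\|_2\le3\eta\qquad\forall v\in\Sigma .
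\end{equation}
In particular, on $\Sigma$ we have $1/2\le\M\le2$, and $\E+\V_\eps$ is bounded independently of $\delta$.

\medskip
\noindent\emph{Step 2: $\J_{\eps,\delta}$ attains its infimum.} We first claim that
\begin{equation}\label{small}
\E(w)+\V_\eps(w)\ge2a\M(w)\qquad\text{if }\M(w)\le4\eta^2 .
\end{equation}
Indeed, if this fails, then $|\{|w|>\eps\}|\le2\V_\eps(w)\le16a\eta^2$. By \eqref{sob} and our choice of $\eta$ and $\eps$,
\[
\M(w)\le2\eps^2\V_\eps(w)+C_0(16a\eta^2)^{2/Q}\E(w)\le\frac{\E(w)+\V_\eps(w)}{2a},
\]
a contradiction.

Now take a minimizing sequence $v_j\in\Sigma$ with $v_j\rightharpoonup v$ and $\M(v_j)\to\M(v)+\mu$. By \eqref{near}, $\M(v)\ge1/2$. If $B_R$ contains the support of $\psi$, then $\M(\chi_2v_j)\le4\eta^2$, so \eqref{small} applies to $\chi_2v_j$. Moreover $\V_\eps(\chi_1v_j)+\V_\eps(\chi_2v_j)\le\V_\eps(v_j)$. Using \eqref{split}, and letting $j\to\infty$ and then $R\to\infty$, we get
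\[
\inf\J_{\eps,\delta}\ge\J_{\eps,\delta}(v)+2a\mu-a\big[(\M(v)+\mu)^\vartheta-\M(v)^\vartheta\big]\ge\J_{\eps,\delta}(v).
\]
Thus the infimum is attained at a function $u_\delta\in\Sigma$. We set
\[
\lambda_\delta:=a\vartheta\M(u_\delta)^{\vartheta-1},\qquad
\beta(s):=\frac{\eps^2s}{(\eps^2+s^2)^2},\qquad f(s):=(\lambda_\delta-\delta)s-\beta(s).
\]
The first and second variations at $u_\delta$ give
\begin{equation}\label{EL}
\Delta_Hu_\delta+f(u_\delta)=-\delta\psi,\qquad
\int\big(|\nabla_H\varphi|^2-f'(u_\delta)\varphi^2\big)+\gamma_\delta\Big(\int u_\delta\varphi\Big)^2\ge0
\end{equation}
for all $\varphi\in S^1$, where
\[
\gamma_\delta=2a\vartheta(1-\vartheta)\M(u_\delta)^{\vartheta-2}=\frac{4\lambda_\delta}{(Q+2)\M(u_\delta)} .
\]

\medskip
\noindent\emph{Step 3: convergence and decay.} We let $\delta\to0$ along a sequence such that $\tilde u_\delta\rightharpoonup u_*$ in $S^1$ and $\tilde u_\delta\to u_*$ a.e. By \eqref{near} and Lemma \ref{compact}, $u_*$ is a minimizer, and
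\[
\|u_*-u_0\|_2\le3\eta,\qquad u_\delta\to u_*\ \text{ in }L^2,\qquad\V(\tilde u_\delta)\to\V(u_*).
\]
Let $B_R$ contain the supports of $u_*$ and $\psi$, and let $G_\delta:=\{u_\delta>\eps^{2/3}\}\setminus B_R$. By Fatou's lemma in $B_R$ and the convergence of $\V(\tilde u_\delta)$, we have $|G_\delta|\to0$.

Let $\zeta$ be bounded, with bounded horizontal gradient, and zero in $B_R$. Testing the equation with $\zeta^2u_\delta$, we get
\[
\E(\zeta u_\delta)+\int\zeta^2u_\delta\beta(u_\delta)\le\int\big(|\nabla_H\zeta|^2+\lambda_\delta\zeta^2\big)u_\delta^2 .
\]
For $0\le s\le\eps^{2/3}$ we have $s\beta(s)\ge\frac14\eps^{-2/3}s^2$. By \eqref{sob} with $G=G_\delta$, the left-hand side is therefore at least $L_\delta\int\zeta^2u_\delta^2$, where
\[
L_\delta:=\min\big\{C_0^{-1}|G_\delta|^{-2/Q},\ \tfrac14\eps^{-2/3}\big\}\to\infty .
\]
We take $\zeta=\chi_2e^{\min\{N,k\}}$ and let $k\to\infty$. For small $\delta$ this gives
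\begin{equation}\label{decay}
\int e^{2N}u_\delta^2\le C,
\end{equation}
with $C$ independent of $\delta$.

For fixed $\delta$, Theorem \ref{known}(iii) and (iv) show that $u_\delta$ is smooth and that all its left-invariant derivatives are bounded. Outside $B_R$ it solves the linear equation $\Delta_Hu_\delta+qu_\delta=0$, where $q=f(u_\delta)/u_\delta$ also has bounded left-invariant derivatives. By \eqref{decay} and the interior estimates on unit balls, all left-invariant derivatives of $u_\delta$ decay exponentially in $N$. Hence $u_\delta$ is a Schwartz function.

\medskip
\noindent\emph{Step 4: symmetry of $u_*$.} Let $c_\delta:=\M(u_\delta)^{-1}\int zu_\delta^2$. By \eqref{decay}, the first and second moments of $u_\delta^2$ in $z$ converge to those of $u_*^2$. In particular, $c_\delta$ converges to a point $c_*$.

The translates $U_\delta(p):=u_\delta((c_\delta,0)\cdot p)$ solve \eqref{eq} with right-hand sides which are supported in a fixed ball and are $O(\delta)$ in $C^2$. They satisfy condition (a) of Proposition \ref{rigid} by \eqref{EL}. For small $\delta$ they satisfy (b), by Lemma \ref{variance} applied to $u_*$. Thus
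\[
\int|\nabla_SU_\delta|^2=O(\delta).
\]
By the Poincar\'e inequality on $S$, the limit $p\mapsto u_*((c_*,0)\cdot p)$ is cylindrically symmetric.

\medskip
\noindent\emph{Step 5: conclusion.} We now let $\eta\to0$, so that $u_*\to u_0$ in $L^2$. Let $u_0$ be supported in the cylinder $\{|z|<R_1\}$. By Step 4, the function $z\mapsto\int_\R u_*^2\,dt$ is radial about $c_*$. If $|c_*|>R_1$, then the cylinder is disjoint from its image under $z\mapsto2c_*-z$, and so it carries at most half of $\M(u_*)$. This is false for small $\eta$. Hence a subsequence of the points $c_*$ converges to some $c$, and $p\mapsto u_0((c,0)\cdot p)$ is cylindrically symmetric.
\end{proof}

\section{Optimal shapes}\label{sec:shape}

Once cylindrical symmetry is known, the reflections in the variable $t$ become available. We use them through polarization (see Brock and Solynin \cite{BS}).

\begin{theorem}\label{shape}
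Let $n\ge6$ and let $u$ be a minimizer. After a left translation, $u$ depends only on $|z|$ and $|t|$, and is nonincreasing in $|t|$. Moreover, there are $R>0$ and a bounded lower semicontinuous function $\ell:[0,R)\to(0,\infty)$ such that
\[
\Omega=\{(z,t):\ |z|<R,\ |t|<\ell(|z|)\}.
\]
\end{theorem}

\begin{proof}
By Theorem \ref{main} and a translation in $t$, we may assume that $u$ is cylindrically symmetric and that $\int tu^2=0$. For cylindrically symmetric functions, $\E(u)=\int(u_r^2+\frac{r^2}{4}u_t^2)$.

Fix $s\in\R$, and let $\check u(z,t):=u(z,2s-t)$. Define $w:=\max\{u,\check u\}$ in $P:=\{t>s\}$ and $w:=\min\{u,\check u\}$ elsewhere. Then $\check u$ and $w$ have the same $\E$, $\M$ and $\V$ as $u$, so they are minimizers with the same $\lambda$.

The set $U:=\{w>0\}\cap P$ is connected. Indeed, two of its points can be joined by a path in $\{w>0\}$. We fold this path into $\overline P$, where $w$ is larger, and then raise it slightly.

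Suppose that $u=\check u$ at a point of $U$. Near that point, $w-u$ and $w-\check u$ are nonnegative solutions of $\Delta_Hv=-\lambda v$ with a zero, so they vanish by Theorem \ref{known}(v). Thus the subsets of $U$ where $u>\check u$, $u<\check u$ and $u=\check u$ are all open. It follows that $u-\check u$ does not change sign in $P$. Since
\[
\int_P(t-s)(u^2-\check u^2)=-s\,\M(u),
\]
we have $u\le\check u$ in $P$ if $s>0$, and $u\ge\check u$ in $P$ if $s<0$. Hence $u$ is even in $t$ and nonincreasing in $|t|$.

As $\Omega$ is connected, the set of $r$ such that $u(r,0)>0$ is an interval. It remains to show that this interval contains $0$. Otherwise, $u$ vanishes on the $t$-axis. For $s>0$ let
\[
u_s(r,t):=u\big((r^{2n}+s^{2n})^{1/(2n)},t\big).
\]
This change of variables preserves the measure and does not increase the radial derivative. So $\V(u_s)\le\V(u)$, and $\M(u_s)=\M(u)-\int_{\{r<s\}}u^2=\M(u)-o(s^{2n})$ as $s\to0$. Since $r^2-(r^{2n}-s^{2n})^{1/n}\ge s^{2n}r^{2-2n}/n$, we also have
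\[
\E(u_s)\le\E(u)-\frac{s^{2n}}{4n}\int_{\{r>s\}}r^{2-2n}u_t^2 .
\]
Therefore $\J(u_s)<0$ for small $s$, which is impossible.
\end{proof}

The next result holds in every dimension. The \emph{horizontal hyperplane} at a point $p$ is the affine hyperplane $p\cdot\{t=0\}$.

\begin{theorem}\label{nonconvex}
Let $n\ge1$ and let $\Omega$ be an optimal domain. For every $p\in\overline\Omega$, the set $\Omega$ meets both sides of the horizontal hyperplane at $p$. In particular, $\overline\Omega$ is not convex, and no convex open set attains \eqref{FK}.
\end{theorem}

\begin{proof}
Suppose that the first statement fails. By the invariances of the problem, we may assume that $0\in\overline\Omega$ and $\Omega\subset\{t<0\}$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $t<0$ we set
\[
w:=A|t|^{3/4}-w_0,\qquad w_0:=\frac{r^2}{4n}\,\chi\Big(\frac{r^2}{|t|}\Big).
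\]
Then $0\le w_0\le|t|$. The function $\Delta_Hw_0$ is homogeneous of degree zero and bounded, and it equals $1$ where $r^2\le|t|$. Moreover
\[
-\Delta_H|t|^{3/4}=\frac{3}{64}\,r^2|t|^{-5/4}
\]
is nonnegative, and is bounded below by a positive constant on $\Omega\cap\{r^2\ge|t|\}$. Hence, for large $A$, we have $w\ge0$ and $-\Delta_Hw\ge1$ in $\Omega$.

The function $u-2\lambda\|u\|_\infty w$ is nonpositive on $\partial\Omega$ and has positive sub-Laplacian in $\Omega$, so it is nonpositive in $\Omega$. Thus $u\le C|t|^{3/4}$ and $\int_{B_\rho}u^2\le C\rho^{Q+3}$. By Theorem \ref{exist}(ii), $u$ vanishes near the origin, which contradicts $0\in\overline\Omega$.

Now suppose that $\overline\Omega$ is convex, and let $\pi$ be the Euclidean projection onto it. The vector $\mathbf n(z,t):=(-\frac12iz,1)$ is normal to the horizontal hyperplane at $(z,t)$. By Brouwer's theorem, the map $p\mapsto\pi(p+\mathbf n(p))$ has a fixed point $p\in\overline\Omega$. Then $\langle\mathbf n(p),q-p\rangle\le0$ for all $q\in\Omega$, which contradicts the first statement. Finally, two open sets which agree up to a null set have the same closure, so the last claim follows from Theorem \ref{exist}.
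\end{proof}

The Kor\'anyi ball and the Pansu ball are convex, so neither is optimal. Applying Theorem \ref{nonconvex} on the $t$-axis, we also see that the domains of Theorem \ref{shape} are indented at both poles.

\begin{corollary}
Let $n\ge6$. The profile $\ell$ of Theorem \ref{shape} satisfies $\limsup_{r\to0}\ell(r)<\sup\ell$.
\end{corollary}

\section{The Faber--Krahn constant of the Grushin Laplacian}\label{sec:gru}

After the substitution $y=2t$, the operator $\Delta_G$ becomes $\Delta_z+|z|^2\partial_y^2$. This is the operator of \cite{LLM} with $h=2n$, $k=1$ and $s=1$. We denote by $\lambda_1^G[\Omega]$ the first Dirichlet eigenvalue of $-\Delta_G$, and by $\E_G(v):=\int(|\nabla_zv|^2+\frac{r^2}{4}v_t^2)$ its quadratic form.

\begin{corollary}\label{grushin}
Let $n\ge6$. Then
\[
\min_\Omega\lambda_1^G[\Omega]\,|\Omega|^{2/Q}=\min_\Omega\lambda_1[\Omega]\,|\Omega|^{2/Q}=C_n ,
\]
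where $\Omega$ ranges over the nonempty open sets of finite measure. Both minima are attained by the domains of Theorem \ref{shape}.
\end{corollary}

\begin{proof}
Let $v\in C_c^\infty(\Omega)$ and $\check v(z,t):=v(z,-t)$. The term $\int(\partial_\theta v)v_t$ in $\E(v)$ changes sign when $v$ is replaced by $\check v$. Hence
\[
2\E_G(v)=\E(v)+\E(\check v)\ge2C_n|\Omega|^{-2/Q}\M(v).
\]
Conversely, let $u$ and $\Omega$ be as in Theorem \ref{shape}. The functions $(u-s)_+$, $s>0$, are admissible for $\lambda_1^G[\Omega]$. They are cylindrically symmetric, so $\E_G$ and $\E$ agree on them. Letting $s\to0$, we get $\lambda_1^G[\Omega]\le\lambda=C_n|\Omega|^{-2/Q}$.
\end{proof}

\begin{remark}
The assumption $n\ge6$ enters only when \eqref{I} is compared with \eqref{II}. For $n\le5$ this comparison fails, and we do not know whether the optimal domains are symmetric. The uniqueness of the profile $\ell$ at given volume and the regularity of $\partial\Omega$ are not addressed here.
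\end{remark}

\end{document}
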